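\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{Remark}{Remark}

\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cac}{\mathcal C}
\newcommand{\ce}{\mathcal E}
\newcommand{\cm}{\mathcal M}
\newcommand{\ff}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\qq}{\mathbf Q}
\newcommand{\rr}{\mathbf R}
\newcommand{\zz}{\mathbf Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\gG}{\Gamma}
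\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\val}{\operatorname{val}}
\numberwithin{equation}{section}

\title{Types of buildings without uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Building, Coxeter group, lattice, arithmetic group}
\subjclass[2020]{20E42, 22E40, 20F65, 51E24, 11S15}

\begin{document}

\begin{abstract}
Uniform lattices in the full automorphism group of a Bruhat--Tits building of dimension at least $2$ are shown to be arithmetic, in every characteristic. This is used to find Coxeter systems, such as $E_{10}$, for which no locally finite building of thickness at least $4$ admits a uniform lattice.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{uniform lattice} on a building $\cac$ is a group of automorphisms which acts on the chambers with finite stabilizers and finitely many orbits. Which Coxeter systems occur as the type of a thick, locally finite building with a uniform lattice? The question goes back to Kantor's work \cite{kantor} on finite geometries which are locally buildings (also see Farb--Hruska--Thomas \cite{fht} and Thomas \cite{thomas}). The main sources of examples are the following.
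\begin{itemize}
\item
Every affine type occurs, by the theorem of Borel--Harder \cite{bh} on $p$-adic groups.
\item
Davis \cite{davis} showed how to keep a uniform lattice while changing entries of the Coxeter matrix to $\infty$.
\item
Every crystallographic type is the type of a Kac--Moody building over $\ff_q$. For large $q$ this building has a nonuniform lattice (Carbone--Garland \cite{cg}, R\'emy \cite{remy}). In some cases the complete Kac--Moody group also has a uniform one (Capdeboscq--Thomas \cite{ct}).
\end{itemize}
Davis records the expectation that Kac--Moody groups usually have no uniform lattices, and Caprace--Monod \cite{cm} observed that this is so in the presence of a suitable affine Levi subgroup. But that is a statement about one group acting on one building. Other negative results, such as that of Kantor--Liebler--Tits \cite{klt}, assume chamber-transitivity. Buildings of a type like $E_{10}$ have not been classified, and as far as we know no type which has thick buildings of finite thickness $q$ was known to exclude uniform lattices on all of them.

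We show here that there are many such types. The first step concerns affine buildings.

\begin{ThmA}
Let $\cb$ be the Bruhat--Tits building of an adjoint, absolutely simple group $G$ of rank $\ge 2$ over a nonarchimedean local field $K$. Then every uniform lattice in $\Aut(\cb)$ has a subgroup of finite index contained in $G(K)$, and so is arithmetic. In particular, every uniform lattice on a thick, locally finite, irreducible affine building of dimension $\ge 3$ is arithmetic.
\end{ThmA}

In characteristic $0$ this is Margulis' theorem. In characteristic $p$ the group $\Aut(K)$ is infinite, so $G(K)$ has infinite index in $\Aut(\cb)$. Lattices with infinite image in $\Aut(K)$ were called \emph{Galois lattices} by Bader--Caprace--L\'ecureux \cite{bcl}, who left their existence open. Theorem~A says that uniform ones do not exist. It settles, for all Bruhat--Tits buildings, the conjecture that a uniform lattice on an irreducible affine building of dimension $\ge2$ is arithmetic or virtually simple (cf L\'ecureux--Witzel \cite{lw}).

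For a node $s$ of a simply laced affine diagram, let $n_s$ be its coefficient in the null root. Thus $1\le n_s\le 6$.

\begin{ThmB}
Let $(W,S)$ be a Coxeter system, let $J\subset S$ be of type $\wt D_n$ $(n\ge 5)$, $\wt E_7$ or $\wt E_8$, and let $t\in S-J$. Suppose that $m(s,t)=3$ for one element $s\in J$ and that $t$ commutes with the rest of $J$. Let $\cac$ be any thick, locally finite building of type $(W,S)$ in which some $t$-panel has $q+1$ chambers. If $q-1$ does not divide $2n_s$, then $\cac$ has no uniform lattice.
\end{ThmB}

The condition on $q$ holds whenever $q>13$. For $E_{10}$ it holds whenever $q\ge 4$. Nothing is assumed about how $\cac$ was constructed, and the lattice is allowed to have torsion. Some consequences are given in \S\ref{ss:examples}.
\begin{itemize}
\item
No finite chamber system of type $E_{10}$ and thickness $\ge 4$ has buildings as its rank $3$ residues.
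\item
For almost all Coxeter matrices of large rank, no locally finite building of thickness $\ge4$ has a uniform lattice.
\item
Changing $m(s,t)$ from $3$ to $\infty$ in the diagram on $J\cup\{t\}$ gives a type which does have uniform lattices, by Davis' construction.
\end{itemize}

Theorem~A is proved in \S\ref{s:galois}. A periodic apartment gives commuting automorphisms of $K$, and Wintenberger's theory of fields of norms shows that they have finite order. In the situation of Theorem~B it follows that every $J$-residue is the building of a $p$-adic group. The extra node $t$ puts a line bundle on this residue (\S\ref{s:none}). The symmetries of the line bundle form a central extension of the $p$-adic group which, by an argument of Deligne, splits over no lattice (\S\ref{s:central}). The torsion which this forces into a uniform lattice of $\cac$ produces a polarity of a finite projective plane without absolute points, and there is no such thing.

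\section{Basic definitions}

\subsection{Buildings and lattices}

We regard a building of type $(W,S)$ as a set of chambers with a Weyl distance, as in Davis \cite[\S1]{davis} or Ronan \cite{ronan}. The set $S$ is finite, automorphisms preserve types, and all buildings are thick and locally finite. A building has \emph{thickness} $q$ if each panel has $q+1$ chambers. If the diagram is connected and simply laced, then all panels have the same size. A chamber counts as a residue of rank $0$.

\begin{lemma}\label{l:residue}
Let $\gG$ be a uniform lattice on $\cac$ and $R$ a residue. The stabilizer $\gG_R$ acts on $R$ with finite kernel, and its image in $\Aut(R)$ is a uniform lattice.
\end{lemma}

\begin{proof}
Chamber stabilizers are finite. An element of $\gG$ which takes one chamber of $R$ to another stabilizes $R$, so $\gG_R$ has finitely many orbits on $R$.
\end{proof}

\subsection{Bruhat--Tits buildings}\label{ss:bt}

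Let $K$ be a nonarchimedean local field with normalized valuation $\val$, residue field $k$ and uniformizer $\varpi$. Let $G$ be an adjoint, absolutely simple $K$-group of rank $\ge2$, with simply connected cover $\wt G$ and building $\cb$. By the classification of Tits \cite{tits86} (see Weiss \cite[Ch.~28]{weiss}), every irreducible affine building of dimension $\ge 3$ arises in this way. For types $\wt D_n$ and $\wt E_n$ the group $G$ is split and the thickness is $|k|$.

Let $H$ be the finite index subgroup of $\Aut(\cb)$ which preserves types in the spherical building at infinity. Each element of $H$ is induced by a unique semilinear automorphism of $G$ (Tits \cite[5.8--5.9]{tits74}; also see \cite{bcl}). So there is a homomorphism
\[
\theta:H\to\Aut(K).
\]
Let $G^+$ be the image of $\wt G(K)$ in $H$. It is closed and normal, it has property (T), and $H/G^+$ is compact. The group $\Ker(\theta)/G^+$ has finite exponent, since $G$ has a finite outer automorphism group and $G(K)/G^+$ is killed by the order of the center of $\wt G$.

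\subsection{Arithmetic groups}\label{ss:arith}

Let $F$ be a number field, $v$ a finite place, and $\bG$ a simply connected, absolutely almost simple $F$-group with $\bG(F_v)$ noncompact. Let $\Sigma$ consist of $v$ and the archimedean places. ``Arithmetic'' will mean $\Sigma$-arithmetic. The completion of $\bG(F)$ with respect to congruence subgroups is the group $\ol G$ of adelic points away from $\Sigma$. Write $\wh G$ for its completion with respect to all arithmetic subgroups. The kernel of $\wh G\to\ol G$ is the \emph{congruence kernel}. We need three known facts.

\begin{theorem}[Margulis {\cite[Ch.~IX]{margulis}}, Venkataramana \cite{venky}, Harder \cite{harder}]\label{t:arith}
With $G$ as in \S\ref{ss:bt}, every uniform lattice in $G(K)$ is arithmetic. If $K$ has characteristic $p$, such a lattice exists only when $G$ has absolute type $A$. If $K$ has characteristic $0$, the lattice is commensurable with the image of an arithmetic subgroup of $\bG(F)$, where $F$ is totally real, $F_v\cong K$, and $\bG$ is a form of $\wt G$ which is compact at the real places.
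\end{theorem}

\begin{theorem}[see Platonov--Rapinchuk {\cite[\S9.1, \S9.5]{plr}}]\label{t:csp}
Suppose $\bG$ has type $D_n$ $(n\ge5)$, $E_7$ or $E_8$ and is split over $F_v$. Then $\bG(F)$ is perfect and the congruence kernel is central in $\wh G$.
\end{theorem}

\begin{theorem}[Prasad--Rapinchuk \cite{pr}]\label{t:meta}
Suppose $\bG$ is not of type $A$. The group of classes of topological central extensions of the full adelic group $\bG(\mathbb A_F)$ by $\rr/\zz$ which split over $\bG(F)$ has order at most the number of roots of unity in $F$.
\end{theorem}

\section{Lattices on affine buildings}\label{s:galois}

\subsection{Commuting automorphisms of a local field}

Suppose $K$ has characteristic $p$. The automorphisms of $K$ which act trivially modulo $\varpi^2$ are \emph{wild}. They form a pro-$p$ subgroup of finite index in $\Aut(K)$.

\begin{theorem}[Wintenberger \cite{win80}; also see Keating \cite{keating}]\label{t:win}
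Let $Q$ be an infinite, closed, topologically finitely generated, abelian group of wild automorphisms of $K$. Then there are a local field $L$ and a totally ramified abelian extension $L_\infty/L$ such that $(K,Q)$ is isomorphic to the field of norms of $L_\infty/L$ with its action of $\Gal(L_\infty/L)$.
\end{theorem}

The multiplicative group of the field of norms is the inverse limit, under the norm maps, of the groups $L'^*$, where $L'/L$ runs over the finite subextensions of $L_\infty/L$ (Wintenberger \cite{win83}). All we shall use is that each projection $K^*\to L'^*$ is a $Q$-equivariant homomorphism which preserves normalized valuations.

If a group $A$ acts on $K$, a \emph{cocycle} is a function $c:A\to K^*$ with $c(ab)=c(a)\,a(c(b))$. For a cocycle $c$, the function $\val\circ\, c$ is a homomorphism $A\to\zz$.

\begin{proposition}\label{p:commute}
Suppose $A\cong\zz^r$, $r\ge2$, acts on $K$ by field automorphisms. Suppose the homomorphisms $\val\circ\,c$, with $c$ a cocycle, span $\Hom(A,\qq)$. Then the image of $A$ in $\Aut(K)$ is finite.
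\end{proposition}

\begin{proof}
In characteristic $0$ the group $\Aut(K)$ is finite. In characteristic $p$ we may pass to a subgroup of finite index and assume that $A$ acts by wild automorphisms. Let $Q$ be the closure of its image and suppose $Q$ is infinite. Choose cocycles $c_1,\dots,c_r$ so that
\[
\phi=(\val\circ\,c_1,\dots,\val\circ\,c_r):A\to\zz^r
\]
is injective, and let $m$ be the index of its image.

Apply Theorem~\ref{t:win}, and let $L'/L$ be a finite subextension, of degree $d$. The map $A\to\Gal(L'/L)$ is onto, so its kernel $A'$ has index $d$. Let $c'_i$ be the composition of $c_i$ with the projection $K^*\to L'^*$. For $a\in A$ and $b\in A'$ we have
\[
c'_i(a)\,a(c'_i(b))=c'_i(ab)=c'_i(ba)=c'_i(b)\,c'_i(a).
\]
Thus $c'_i(b)$ is fixed by $\Gal(L'/L)$, ie, it lies in $L$. Since $L'/L$ is totally ramified, its valuation in $L'$ is divisible by $d$. So $\phi(A')\subset d\zz^r$. Comparing indices gives $d^r\le md$. As $r\ge2$, the degree $d$ is bounded. This contradicts the assumption that $Q$ is infinite.
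\end{proof}

\subsection{Periodic apartments}

For the rest of this section $\gG$ is a uniform lattice in $H$ and
\[
N:=\gG\cap G^+.
\]

\begin{proposition}\label{p:nontrivial}
The normal subgroup $N$ is nontrivial.
\end{proposition}

\begin{proof}
By Caprace--Ciobotaru \cite[Thm.~1.2]{cc}, $\gG$ contains a strongly regular hyperbolic element $\gamma$. For such an element the set of points of minimal displacement is a single apartment $\ca$. The centralizer of $\gamma$ in $\gG$ acts cocompactly on $\ca$. Indeed, each point of $\ca$ can be moved into a fixed compact set by some $\delta\in\gG$, and then $\delta\gamma\delta^{-1}$ has only finitely many possible values. By Bieberbach's theorem the centralizer contains a subgroup $A\cong\zz^r$ acting on $\ca$ as a lattice of translations, where $r\ge2$ is the rank of $G$.

Let $T$ be the maximal split torus corresponding to $\ca$. Let $M\subset H$ be the group of elements which preserve $\ca$ and translate it, and let $M_0$ be the subgroup which fixes $\ca$ pointwise. An element $h\in M$ fixes the boundary of $\ca$. So it normalizes $T$ and preserves each root space $\mathfrak g_\alpha$ of $T$ in the Lie algebra of $G$, acting on it $\theta(h)$-semilinearly. Choose a nonzero vector $e_\alpha$ in the top exterior power of $\mathfrak g_\alpha$ and write $h(e_\alpha)=c_\alpha(h)e_\alpha$. Then $c_\alpha$ is a cocycle on $M$.

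The homomorphism $\val\circ\,c_\alpha$ vanishes on the profinite group $M_0$. (Each element of $M_0$ lies in a procyclic subgroup, which is the product of a $2$-divisible group and a $3$-divisible group.) For $h\in T(K)\cap H$ its value is $\dim(\mathfrak g_\alpha)\val(\alpha(h))$. The image of $T(K)\cap H$ has finite index in the translation group $M/M_0$. Since the roots span the rational character group of $T$, the homomorphisms $\val\circ\,c_\alpha$ span $\Hom(M/M_0,\qq)$, which is $\Hom(A,\qq)$.

By Proposition~\ref{p:commute}, $\theta(A)$ is finite. Since $\Ker(\theta)/G^+$ has finite exponent, every element of $A$ has a nontrivial power in $G^+$.
\end{proof}

\subsection{The index of $N$}

What remains is a normal subgroup theorem for $\gG$. We follow the method of Margulis \cite[Ch.~IV]{margulis}, using the following in place of his factor theorem. Let $\Omega$ be the set of chambers at infinity, with its $H$-invariant measure class. It is the quotient of $\wt G(K)$ by a minimal parabolic subgroup.

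\begin{theorem}[Nevo--Zimmer \cite{nz}; for all local fields, Levit \cite{levit}]\label{t:ift}
Suppose $\wt G(K)$ acts ergodically on a standard probability space $Z$, preserving the measure. Every invariant von Neumann subalgebra of $L^\infty(Z\times\Omega)$ which contains $L^\infty(Z)$ has the form $L^\infty(Z\times\Omega')$, where $\Omega'$ is the quotient of $\wt G(K)$ by a larger (possibly equal) parabolic subgroup.
\end{theorem}

\begin{proposition}\label{p:index}
The subgroup $N$ has finite index in $\gG$.
\end{proposition}

\begin{proof}
Let $H'$ be the closure of $G^+\gG$ and put $Z:=H'/\gG$. The action of $G^+$ on $Z$ is ergodic, because $\gG$ has dense image in the compact group $H'/G^+$. Let $\cm$ be the algebra of those $f\in L^\infty(Z\times\Omega)$ for which $f(h\gG,\cdot)$ is invariant under $hNh^{-1}$, for almost all $h\gG$. It is $G^+$-invariant and contains $L^\infty(Z)$. So $\cm=L^\infty(Z\times\Omega')$, with $\Omega'$ as in Theorem~\ref{t:ift}. Then almost every conjugate $hNh^{-1}$ acts trivially on $\Omega'$. But $G^+$ acts faithfully on $\Omega'$ unless $\Omega'$ is a point, and $N$ is nontrivial by Proposition~\ref{p:nontrivial}. Hence $\cm=L^\infty(Z)$.

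It follows that $N$ is ergodic on $\Omega$. Indeed, if $f_0$ is an $N$-invariant function on $\Omega$, put $f(h\gG,\xi):=f_0(h^{-1}\xi)$, for $h$ in a Borel fundamental domain for $\gG$. Then $f\in\cm$, so $f_0$ is constant.

The group $H'$ is transitive on $\Omega$. Its stabilizers are amenable, being extensions of an amenable group by a compact one. So the action of $\gG$ on $\Omega$ is amenable. If $\gG/N$ acts on a compact metric space, there is therefore a measurable $\gG$-map from $\Omega$ to the probability measures on that space (Zimmer \cite[\S4.3]{zimmer}). This map is $N$-invariant, hence constant, and its value is an invariant measure. So $\gG/N$ is amenable. On the other hand $H'$ has property (T), since $G^+$ does and $H'/G^+$ is compact. So $\gG$ has property (T), and $\gG/N$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem A]
Intersect the given lattice with $H$, and apply Proposition~\ref{p:index} and Theorem~\ref{t:arith}.
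\end{proof}

\begin{corollary}\label{c:charp}
If $K$ has characteristic $p$ and $G$ is not of absolute type $A$, then $\Aut(\cb)$ contains no uniform lattice.
\end{corollary}

\section{A central extension}\label{s:central}

In this section $G$ is split and simply laced. The building $\cb$ has type $(W_J,J)$, and $s\in J$ is fixed.

\subsection{Linearizations}

For a chamber $c$, let $x(c)$ be its vertex of type $s$, ie, the residue of type $J-\{s\}$ containing $c$. For a residue $\rho$ of rank $\le2$, put
\[
P(\rho):=\{x(c)\mid c\in\rho\}.
\]
This is a point if $s$ is not in the type of $\rho$. It is a projective plane if $\rho$ has type $\{s,s'\}$ with $m(s,s')=3$, and it is a projective line in the remaining cases. More precisely, $P(\rho)$ is the set of $k$-points of a flag variety of the reductive quotient of the parahoric group of $\rho$, and this variety is a projective space over $k$. The inclusions $P(\rho')\subset P(\rho)$, and the maps induced by elements of $\wt G(K)$, are \emph{projective}, ie, they are induced by $k$-linear maps.

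\begin{definition}
A \emph{linearization} $E$ of $\cb$ consists of
\begin{itemize}
\item
a functor $\rho\mapsto E_\rho$ from the poset of residues of rank $\le2$ to $k$-vector spaces and injective linear maps, and
\item
projective isomorphisms $\pp(E_\rho)\to P(\rho)$ which commute with inclusions.
\end{itemize}
\end{definition}

This is a presheaf of the kind considered by Ronan--Smith \cite{rs}. It plays the role of a line bundle, with fiber $E_c$ at the chamber $c$.

\begin{lemma}\label{l:unique}
Any two linearizations are isomorphic. The automorphisms of a linearization are the scalars $k^*$.
\end{lemma}

\begin{proof}
Let $E$, $E'$ be two of them. For each $\rho$, the linear maps $E_\rho\to E'_\rho$ which induce the identity of $P(\rho)$ form a principal homogeneous space for $k^*$. Restriction to a smaller residue is a bijection between these spaces. So an isomorphism $E_c\to E'_c$ can be transported along any gallery, and a closed gallery inside a rank $2$ residue has trivial holonomy. Since buildings are connected and simply $2$-connected (Ronan \cite[Thm.~4.3]{ronan}), an isomorphism at one chamber extends uniquely to an isomorphism $E\to E'$.
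\end{proof}

Suppose $E$ is a linearization. Let $\ce$ be the group of pairs $(g,\phi)$, where $g\in\wt G(K)$ and $\phi$ is a family of linear maps $E_\rho\to E_{g\rho}$, compatible with inclusions, which induce the maps $g:P(\rho)\to P(g\rho)$. The pullback of $E$ by $g$ is again a linearization. So Lemma~\ref{l:unique} gives a central extension
\begin{equation}\label{e:ext}
1\to k^*\to\ce\to\wt G(K)\to1.
\end{equation}
Give $\ce$ the topology induced by that of $\wt G(K)$ and by pointwise convergence on the $E_\rho$. The subgroup fixing a nonzero vector of $E_c$ is compact and open, and it maps isomorphically onto the Iwahori subgroup of $c$. So \eqref{e:ext} is an extension of locally compact groups.

The next lemma says that the commutator on a split torus is a power of the tame symbol. Normalize the inner product on the coroot lattice so that coroots have squared length $2$.

\begin{lemma}\label{l:commutator}
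Let $\lambda,\mu$ be cocharacters of a maximal split torus of $\wt G$, and let $u\in K$ be a unit with image $\bar u\in k^*$. The commutator of lifts of $\lambda(\varpi)$ and $\mu(u)$ to $\ce$ is $\bar u^{\pm n_s(\lambda,\mu)}$.
\end{lemma}

\begin{proof}
Put $a=\lambda(\varpi)$ and $b=\mu(u)$, and choose lifts $\tilde a,\tilde b$. The element $b$ fixes the apartment $\ca$ of the torus. So for each chamber $c$ of $\ca$, $\tilde b$ acts on the line $E_c$ by a scalar $\beta(c)$. Regard $\ca$ as a Euclidean space and $x(c)$ as a point in it. We claim that
\begin{equation}\label{e:beta}
\beta(c')/\beta(c)=\bar u^{\,\epsilon n_s(x(c')-x(c),\,\mu)}
\end{equation}
for all chambers $c,c'$ of $\ca$, where the sign $\epsilon$ depends only on conventions.

It is enough to check this when $c$ and $c'$ lie in a common panel $\sigma$. If the type of $\sigma$ is not $s$, both sides are $1$. Otherwise, let $\alpha$ be the linear part of the affine root which vanishes on the wall of $\sigma$ and is positive on $c$. The lines $E_c$ and $E_{c'}$ are eigenlines of $\tilde b$ in the plane $E_\sigma$. So $\beta(c')/\beta(c)$ is the multiplier of $b$ at the fixed point $x(c)$ of the projective line $P(\sigma)$. The root groups of the wall give affine coordinates on $P(\sigma)$, so this multiplier is $\bar u^{-\epsilon\langle\alpha,\mu\rangle}$. The simple affine roots of $c$, weighted by the coefficients of the null root, add up to the constant function $1$. All of them except the one of type $s$ vanish at $x(c)$, so that one has value $1/n_s$ there. Since $x(c')$ is the reflection of $x(c)$ in the wall, $x(c')-x(c)=-\alpha^\vee/n_s$. This proves \eqref{e:beta}.

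On $E_{ac}$ the element $\tilde a\tilde b\tilde a^{-1}$ acts by $\beta(c)$, while $\tilde b$ acts by $\beta(ac)$. The element $a$ translates $\ca$ by $\pm\lambda$. Now apply \eqref{e:beta} with $c'=ac$.
\end{proof}

\subsection{Failure to split}

The argument in the next proof is due to Deligne \cite{deligne}; Raghunathan \cite{rag} applied it to uniform lattices. We give it in the form needed here.

\begin{proposition}\label{p:deligne}
Suppose $G$ has type $D_n$ $(n\ge5)$, $E_7$ or $E_8$, that $K$ has characteristic $0$, and that $|k|-1$ does not divide $2n_s$. Let $F$, $v$, $\bG$ be as in Theorem~\ref{t:arith}. Then \eqref{e:ext} does not split over any arithmetic subgroup of $\bG(F)$.
\end{proposition}

\begin{proof}
Suppose $\psi:\Lambda\to\ce$ is a splitting over an arithmetic subgroup. Let $\ce_F$ be the preimage of $\bG(F)$ in $\ce$. For $g\in\ce_F$, the splitting $\psi$ and its conjugate by $g$ differ, where both are defined, by a homomorphism to the finite group $k^*$. So they agree on a subgroup of finite index. Hence the groups $\psi(\Lambda')$, with $\Lambda'$ of finite index in $\Lambda$, are a basis of neighborhoods of $1$ for a group topology on $\ce_F$. The completion $\wh\ce$ is a central extension of $\wh G$ by $k^*$.

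Let $D$ be the kernel of $\wh\ce\to\ol G$. It is compact, and $D/k^*$ is the congruence kernel. By Theorem~\ref{t:csp}, commutation with an element of $D$ is a continuous homomorphism $\wh\ce\to k^*$. On the dense subgroup $\ce_F$ this homomorphism factors through the perfect group $\bG(F)$, so it is trivial. Thus $D$ is central in $\wh\ce$.

Write $\mathbb T$ for the circle group, and choose a continuous character $\chi:D\to\mathbb T$ which is faithful on $k^*$. The group
\[
(\ce\times\wh\ce\times\mathbb T)\big/\{(z,d,\chi(z)^{-1}\chi(d))\mid z\in k^*,\ d\in D\}
\]
is a central extension of $\bG(F_v)\times\ol G$ by $\mathbb T$. The diagonal embedding of $\ce_F$ splits it over $\bG(F)$. Pull it back to $\bG(\mathbb A_F)$. Since the only roots of unity in the totally real field $F$ are $\pm1$, Theorem~\ref{t:meta} shows that twice its class is zero. Its restriction to $\bG(F_v)$ is the pushout of \eqref{e:ext} by $\chi$. So the commutator of lifts to $\ce$ of two commuting elements has order at most $2$.

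In Lemma~\ref{l:commutator} take coroots with $(\lambda,\mu)=-1$ and let $\bar u$ generate $k^*$. We get $\bar u^{2n_s}=1$, contrary to the hypothesis.
\end{proof}

\section{Buildings without uniform lattices}\label{s:none}

By Lemma~\ref{l:residue}, in proving Theorem~B we may replace $\cac$ by the $(J\cup\{t\})$-residue containing the given panel. So assume that $S=J\cup\{t\}$ and that $\cac$ has thickness $q$. Call the $J$-residues of $\cac$ its \emph{points}. Each point is the Bruhat--Tits building of a split group over a local field with residue field of order $q$. The field may depend on the point.

\subsection{The tangent space at a point}

Fix a point $o$. Write $\cb$ for $o$ regarded as a building, and use the notation of \S\ref{s:central}.

\begin{proposition}\label{p:tangent}
There is a linearization $E$ of $\cb$ which is natural in the following sense. Let $\gamma$ be an automorphism of $\cac$ which stabilizes $\cb$ and acts on it as an element $g\in\wt G(K)$. Then $\gamma$ induces maps $E_\rho\to E_{g\rho}$, and these define a lift of $g$ to $\ce$.
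\end{proposition}

\begin{proof}
Let $\rho\subset\cb$ be a residue of type $I$, with $|I|\le2$. Let $\hat\rho$ be the $(I\cup\{t\})$-residue of $\cac$ containing it, and let $\Pi(\rho)$ be the set of points which meet $\hat\rho$. The component of $t$ in the diagram of $I\cup\{t\}$ has type $A_d$, where $d=\dim P(\rho)+1$, and $t$ is an end node of it. So $\Pi(\rho)$ is a projective space of dimension $d$ containing $o$. Its lines are the sets of points which meet a $t$-panel of $\hat\rho$.

Since $t$ commutes with $J-\{s\}$, the line $\Pi(c)$ depends only on $x(c)$. The rule $x(c)\mapsto\Pi(c)$ identifies $P(\rho)$ with the space of lines of $\Pi(\rho)$ through $o$. If $\rho'\subset\rho$, then $\Pi(\rho')$ is a subspace of $\Pi(\rho)$.

We give each $\Pi(\rho)$ a \emph{$k$-structure}, ie, a collineation with $\pp^d(k)$, well-defined up to $PGL_{d+1}(k)$. If $d=3$, then $\Pi(\rho)$ is Desarguesian. So it has a $k$-structure which induces the given one on $P(\rho)$. If $d=2$, then $\Pi(\rho)=\Pi(\sigma)$ for an $s$-panel $\sigma$. Since $s$ has a neighbor in the diagram of $J$, this plane lies in one of the $3$-dimensional spaces, so it too has such a $k$-structure. In both cases the structure is unique, because a nontrivial automorphism of $k$ does not induce a projective transformation of $\pp^1(k)$. By uniqueness, the inclusion of a plane in a $3$-dimensional space is projective.

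Finally, give the line $\Pi(c)$ the $k$-structure induced from the plane $\Pi(\sigma)$, where $\sigma$ is the $s$-panel of $c$. Suppose $c'$ is $s'$-adjacent to $c$, with $s'\in J-\{s\}$, and $\sigma'$ is its $s$-panel. Then $\Pi(\sigma)$ and $\Pi(\sigma')$ are both projective subspaces of $\Pi(\rho)$, where $\rho$ is the $\{s,s'\}$-residue of $c$. So they induce the same structure on the line $\Pi(c)=\Pi(c')$. Thus the structure depends only on $x(c)$, and all the inclusions $\Pi(\rho')\subset\Pi(\rho)$ are projective.

Define $E_\rho$ to be the tangent space of $\Pi(\rho)$ at $o$. In other words, if $\Pi(\rho)=\pp(V)$ and $o$ corresponds to the line $V_o\subset V$, then
\[
E_\rho:=\Hom(V_o,V/V_o).
\]
This is functorial for projective embeddings, and $\pp(E_\rho)$ is the space of lines through $o$, which is $P(\rho)$. So $E$ is a linearization.

An automorphism $\gamma$ as in the statement is projective on the $P(\rho)$. By uniqueness of the $k$-structures it is projective on the $\Pi(\rho)$, and so it acts on their tangent spaces.
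\end{proof}

\subsection{Homologies}

Now suppose that $\gG$ is a uniform lattice on $\cac$ and that $q-1$ does not divide $2n_s$. For a point $o$, let $Z_o$ be the finite group of elements of $\gG$ which fix every chamber of $o$. It acts on the linearization at $o$ by scalars.

\begin{lemma}\label{l:homology}
For every point $o$, the center of $Z_o$ contains an element $z_o$ which acts on the linearization at $o$ by a scalar different from $1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:residue}, the image of the stabilizer $\gG_o$ is a uniform lattice on $\cb$. By Corollary~\ref{c:charp}, the field $K$ has characteristic $0$, and by Theorem~A this lattice is arithmetic. The centralizer $C$ of the finite normal subgroup $Z_o$ has finite index in $\gG_o$. So there is a torsion-free arithmetic subgroup $\Lambda\subset\bG(F)$ whose image in $\Aut(\cb)$ lies in the image of $C$. Being torsion-free, $\Lambda$ embeds in $\Aut(\cb)$.

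Let $C'$ be the preimage of $\Lambda$ in $C$. The kernel of the surjection $C'\to\Lambda$ is the center of $Z_o$. Proposition~\ref{p:tangent} lifts this surjection to a homomorphism $C'\to\ce$. If the lift were trivial on the center of $Z_o$, it would split \eqref{e:ext} over $\Lambda$. This is impossible by Proposition~\ref{p:deligne}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose $\gG$ exists. Choose a residue of type $\{s,t\}$, and let $\Pi$ be the finite projective plane formed by the points which meet it. Let $o\in\Pi$. Each element of $Z_o$ preserves $\Pi$ and fixes every line through $o$. Since $z_o$ acts on the tangent space at $o$ by a scalar different from $1$, it is a homology with center $o$. Its axis is a line $o^\perp$ which does not contain $o$. It fixes each point of $o^\perp$, and the only lines it fixes are $o^\perp$ and the lines through $o$.

Since $z_o$ is central in $Z_o$, the axis $o^\perp$ is the unique line which misses $o$ and is preserved by all of $Z_o$. It follows that $(\gamma o)^\perp=\gamma(o^\perp)$ for each $\gamma\in\gG$ which preserves the chosen residue.

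Let $y\in o^\perp$. Then $z_o$ fixes $y$, hence it fixes the line $y^\perp$. This line is not $o^\perp$, because $y\notin y^\perp$. So it passes through $o$. Thus
\begin{equation}\label{e:polar}
y\in o^\perp\iff o\in y^\perp.
\end{equation}
The map $o\mapsto o^\perp$ is injective. For suppose that $o_1\ne o_2$ and $o_1^\perp=o_2^\perp$. Let $y$ be the point where this line meets the line $o_1o_2$. By \eqref{e:polar}, $y^\perp$ contains $o_1$ and $o_2$, and so it contains $y$, which is false.

Therefore $o\mapsto o^\perp$ is a polarity of $\Pi$ in which no point lies on its polar line. Baer \cite{baer} showed that a finite plane has no such polarity. Indeed, the relation \eqref{e:polar} would have a symmetric incidence matrix of trace $0$, with the simple eigenvalue $q+1$ and all other eigenvalues $\pm\sqrt q$. Then $q+1$ would be an integer multiple of $\sqrt q$, which is impossible for $q\ge2$.
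\end{proof}

\begin{Remark}
Given Theorem~A, the restriction to $\wt D_n$ $(n\ge5)$, $\wt E_7$ and $\wt E_8$ comes only from Theorem~\ref{t:csp}. The same proof would apply to $\wt D_4$ and $\wt E_6$ if the conclusion of that theorem were known for all the relevant anisotropic groups of types $D_4$ and $E_6$, as is conjectured.
\end{Remark}

\subsection{Examples}\label{ss:examples}

\begin{example}(\emph{Trees})
Suppose the diagram is a simply laced tree. The hypothesis of Theorem~B holds as soon as the tree properly contains $\wt D_n$ $(n\ge5)$, $\wt E_7$ or $\wt E_8$. This covers every tree with at least two branch points, other than $\wt D_n$ itself. It also covers every three-armed tree $T_{a,b,c}$ with $1/a+1/b+1/c<1$, other than $T_{3,3,4}$ and $T_{3,3,5}$. For $E_n=T_{2,3,n-3}$, $n\ge10$, we have $n_s=1$. So no building of type $E_n$, $n\ge 10$, and thickness $\ge4$ has a uniform lattice.
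\end{example}

\begin{example}(\emph{Finite chamber systems})
Suppose a finite, connected chamber system of type $E_{10}$ has buildings as its rank $3$ residues. By Tits \cite{tits81} its universal $2$-cover is a building. The group of deck transformations is a uniform lattice on it. So there is no such chamber system of thickness $\ge4$. In contrast, finite quotients of $p$-adic buildings give such chamber systems of type $E_9=\wt E_8$ for every prime power $q$.
\end{example}

\begin{example}(\emph{Generic types})
Choose the off-diagonal entries of a Coxeter matrix of rank $n$ independently, according to a fixed distribution which gives positive probability to $2$ and to $3$. With probability tending to $1$ as $n\to\infty$, one of $\lfloor n/10\rfloor$ fixed disjoint sets of ten nodes spans $E_{10}$. Then no building of this type whose panels all have at least $5$ chambers has a uniform lattice. If the distribution is supported on $\{2,3,4,6,\infty\}$, Kac--Moody groups provide such buildings, with chamber-transitive automorphism groups.
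\end{example}

\begin{example}(\emph{Changing the label})
Let $\cb$ be the building of type $(W_J,J)$ of a split group over a $p$-adic field. It has a uniform lattice by Borel--Harder \cite{bh}. So does the product of $\cb$ with a finite building of rank one, and this product has type $J\cup\{t\}$ with $m(s,t)=2$. The covering space construction of Davis \cite[\S2]{davis} changes $m(s,t)$ to $\infty$, and the lifts of the lattice form a uniform lattice on the new building. So the conclusion of Theorem~B fails for the labels $2$ and $\infty$.
\end{example}

\section{Kac--Moody buildings and some questions}

For the buildings of Kac--Moody groups, Theorem~A gives more than Theorem~B. The result applies to the full automorphism group, and there is no condition on $q$ or on the rest of the diagram.

\begin{corollary}
Let $\cac$ be the building of a split Kac--Moody group over a finite field. If the diagram has a full subdiagram of type $\wt D_n$ $(n\ge4)$, $\wt E_6$, $\wt E_7$ or $\wt E_8$, then $\Aut(\cac)$ contains no uniform lattice.
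\end{corollary}

\begin{proof}
The corresponding residues are Bruhat--Tits buildings of split groups over a local field of characteristic $p$. Apply Lemma~\ref{l:residue} and Corollary~\ref{c:charp}.
\end{proof}

Several cases are left open. The proof of Theorem~B gives nothing when $q$ is $2$ or $3$, since then $k^*$ has order at most $2$. It also gives nothing for affine subdiagrams of type $\wt A_n$, since the corresponding groups have uniform lattices in characteristic $p$.

\begin{Question}
Does some building of type $E_{10}$ and thickness $2$ or $3$ have a uniform lattice? By Corollary~\ref{c:charp} all its affine residues would have characteristic $0$. Can a building of type $E_{10}$ have such a residue at all?
\end{Question}

The proof of Proposition~\ref{p:nontrivial} uses cocompactness to find a periodic apartment.

\begin{Question}
Is Theorem~A true for nonuniform lattices?
\end{Question}

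\end{document}
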